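\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HL}{\mathbb H_L}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\bx}{\mathbf x}
\newcommand{\eu}{\mathsf e}
\newcommand{\ve}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Red}{\mathrm{Red}}

\begin{document}
\title[Wallcrossing for families]{Instanton counting and wallcrossing for families of $4$-manifolds}
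\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the wallcrossing of the $SO(3)$ Donaldson invariants of an arbitrary smooth family of closed simply connected $4$-manifolds. It is the residue of the exponential of the fibre integral of Nekrasov's free energy, with $\ve_1,\ve_2$ replaced by the Chern roots of the vertical tangent bundle. Thus the terms of all genera occur in $4$-dimensional topology, as G\"ottsche, Nakajima and Yoshioka expected. Special cases are an equivariant wallcrossing formula for smooth torus actions and the Kotschick--Morgan conjecture. The proof uses no gluing maps.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a closed oriented simply connected $4$-manifold. Its Donaldson invariants are intersection numbers on moduli spaces of anti-self-dual (ASD) connections. They can change only when the metric crosses a wall, that is, when a reducible solution appears. Walls have codimension $b_+$ in the space of metrics, so a generic path avoids them if $b_+>1$. Donaldson \cite{D3} proposed to study fibre bundles with fibre $X$ in the same way. This gives cohomology classes on the base, and one-parameter families already detect exotic diffeomorphisms \cite{Ru}. When the base has large dimension, walls occur for every value of $b_+$.

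The change is hard to compute because a reducible connection can carry any number $l$ of point-like instantons. It then contributes a copy of $\Sym^lX$ to the singular part of the Uhlenbeck compactification. For a single manifold with $b_+=1$, Kotschick and Morgan \cite{KM} conjectured that the contribution is a polynomial in the class $\xi$ of the reduction and the intersection form, with homotopy invariant coefficients. See \cite{KM,Le} for small $l$. G\"ottsche \cite{G} deduced a modular formula from the conjecture, and Moore and Witten \cite{MW} found the same formula by a physical argument. Chen's preprint \cite{Ch} gives a proof of the conjecture through a resolved bubble tree compactification, and Feehan and Leness \cite{FL} derive it from a hypothesis on gluing maps.

For families no general formula seems to have been known. The Seiberg--Witten analogue, where there is no bubbling, is due to Li and Liu \cite{LL}. Baraglia \cite{Ba} used the instanton cobordism of a definite family as a heuristic. Cushing, Moore, Ro\v cek and Saxena \cite{CMRS} found a wallcrossing term in the path integral for families and asked for a tractable expression for it.

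Nekrasov's partition function \cite{Ne} is the generating function of the equivariant volumes of the framed instanton moduli spaces on $\R^4$. Its free energy has an expansion
\[
\F=\ve_1\ve_2\log Z=\sum_{n,g\ge0}(\ve_1+\ve_2)^{2n}(\ve_1\ve_2)^g\,\F^{(n,g)}(t;\Lambda),
\]
whose leading term is the Seiberg--Witten prepotential \cite{NY,NO}. G\"ottsche, Nakajima and Yoshioka \cite{GNY} expressed the equivariant wallcrossing of a toric surface through a product of partition functions. Together with Mochizuki's work \cite{Mo} this proved the modular formula for projective surfaces. Only the terms with $n+g\le1$ enter that formula. In their introduction they expect that the toric result is a special case of a wallcrossing formula for families, and hence that the higher terms also belong to $4$-dimensional topology.

In this paper we prove that this is so. Let $\pi\colon\X\to B$ be a smooth bundle with fibre $X$ over a compact oriented manifold, with a family of metrics which meets no wall over $\partial B$. Our main result (Theorem~\ref{main}) says that the generating function of the invariants of the boundary family is
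\[
\pm\frac12\int_W\Res\,\exp\pi_*\F(t+\xi;\Lambda e^{\alpha/4}).
\]
Here $W$ is the wall, $\alpha$ records the $\mu$-classes, and $\ve_1,\ve_2$ are the Chern roots of the vertical tangent bundle. So $\F^{(n,g)}$ is coupled to the Miller--Morita--Mumford class $\pi_*((p_1+2\eu)^n\eu^g)$. There is no restriction on $b_+$ or $\dim B$, no complex structure is needed, and the reducibles may be obstructed.

The proof does not parametrize a neighbourhood of the reducibles. In \S\ref{local} we add to the connection a harmonic section, which fixes the gauge away from the bubbles. There the equations become a small perturbation of a linear elliptic system, and the rest of the manifold enters only through a Green's operator. Green's operators form a convex set and restrict to open subsets. We can therefore attach a cohomology class to any family of germs of $4$-manifolds around $l$ points, even when the points collide. In \S\ref{comparison} we show that this class is determined by the case of $\R^4$, where it is a coefficient of $Z$. The main theorem is proved in \S\ref{global}. In \S\ref{special} we specialize it to $b_+=1$, to torus actions and to a single manifold.

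Several ingredients are adapted from other work. Fixing a gauge by a lowest eigensection is the Laplacian gauge of lattice theory \cite{VW}. The control of obstructions under bubbling by the Weitzenb\"ock formula goes back to Taubes \cite{Ta}. Equivariant localization at the reducibles is also used in \cite{Ch}. The argument in \S\ref{universal} is close to Kazarian's treatment of multisingularities \cite{Kz} and uses the Euler class criterion of Atiyah and Bott \cite{AB}.

We do not treat higher rank, nor the relation with the Seiberg--Witten invariants of families. The latter would need a version of \S\ref{local} with spinors, for which the bubbles themselves create obstructions.

\tableofcontents

\section{Background material}

All spaces on which we integrate are locally compact, metrizable and of finite cohomological dimension. We use sheaf cohomology and Borel--Moore homology, with rational coefficients unless stated otherwise. We write $H^*_{S^1}(\mathrm{pt})=\Q[t]$, and $\Res$ is the coefficient of $t^{-1}$. Euler classes are denoted by $\eu$ and Thom classes by $\Th$.

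\subsection{Integration}\label{integration}
A \emph{pseudomanifold} of dimension $d$ is a space $N$ with an open subset $N^\circ$ which is an oriented $d$-manifold and whose complement has cohomological dimension at most $d-2$. Then $H_d(N)=H_d(N^\circ)$. So $N$ has a fundamental class, and identities in $H_d(N)$ can be checked on $N^\circ$. We use three standard facts.
\begin{itemize}
\item[(a)] Let $\sigma$ be a section of an oriented vector bundle of rank $r$ over $N$, smooth and transverse to zero on $N^\circ$. If $\sigma^{-1}(0)\setminus N^\circ$ has dimension at most $d-r-2$, then $\sigma^*\Th\cap[N]=[\sigma^{-1}(0)]$.
\item[(b)] Let $p\colon M\to S$ be a map to a compact manifold. Suppose it is a submersion with oriented $d$-dimensional fibres on an open set $M^\circ$, and the fibres of $M\setminus M^\circ$ have dimension at most $d-2$. Then $R^jp_!\Q=0$ for $j>d$, and $R^dp_!\Q$ is the same as for $M^\circ$. This gives a fibre integral $p_*\colon H_c^*(M)\to H^{*-d}(S)$, compatible with base change, fibre products and open inclusions.
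\item[(c)] If $S^1$ acts on $N$, the restriction $H^*_{S^1,c}(N)\to H_c^*(N^{S^1})[t]$ becomes an isomorphism when $t$ is inverted. We write $\tilde\eta$ for the localized class which restricts to $\eta$.
\end{itemize}
Equivariant classes are defined through the spaces $N_j=N\times_{S^1}S^{2j+1}$, so (a) and (b) also hold equivariantly. The following is a form of Kalkman's formula \cite{Ka} which needs no normal bundle.

\begin{Lemma}\label{residue}
Let $S^1$ act freely outside $N^{S^1}$, and put $Q=(N\setminus N^{S^1})/S^1$. Let $\nu$ be an equivariant homology class on $N$ whose restriction to the free part is the pullback of a class $\nu_Q$. Let $\delta\colon H_c^*(N^{S^1})[t]\to H_c^{*+1}(Q)$ be the coboundary. Then
\[
\langle\delta\eta,\nu_Q\rangle=\pm\Res\langle\tilde\eta,\nu\rangle,
\]
with a sign depending only on the parity of $\deg\eta$.
\end{Lemma}

\begin{proof}
Choose $j\ge1$ such that $t^j\eta$ extends to $\eta_2\in H^*_{S^1,c}(N)$. The residue is the value of $\eta_2$ on the class induced by $\nu$ on $N_{j-1}$. Up to homotopy $N_{j-1}$ is a sphere bundle with Euler class $t^j$ over the Borel construction. Its cochains are thus obtained from the equivariant cochains by adjoining an element $y$ with $dy=t^j$, and integration over the sphere takes the coefficient of $y$.

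Extend a cocycle representing $\eta$ to a compactly supported cochain $\eta_1$ on $N$. Represent $\eta_2$ by a cocycle which agrees with $t^j\eta_1$ on the fixed set. Then
\[
\eta_2-d(y\eta_1)=\eta_2-t^j\eta_1+y\,d\eta_1
\]
vanishes on the fixed set, so it can be evaluated on the $S^{2j-1}$-bundle over $Q$. Its integral over the sphere is $d\eta_1$, which represents $\delta\eta$.
\end{proof}

\subsection{Donaldson invariants of families}\label{donaldson}
Let $X$ be a closed oriented simply connected smooth $4$-manifold. Let $\pi\colon\X\to B$ be a smooth oriented bundle with fibre $X$ over a compact oriented manifold, possibly with boundary. We fix a nonzero monodromy invariant class $w\in H^2(X,\Z/2)$ and an integer $k\equiv-w^2\pmod4$. A family of metrics determines the bundle $H^+\to B$ of self-dual harmonic forms. It also determines the compact space $\overline M\to B$ of ideal ASD $SO(3)$-connections with $w_2=w$ and $p_1=-k$ (see \cite[\S4.4]{DK}).

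Let $\widehat B\to B$ be the covering space of pairs $(b,\xi)$, where $\xi\in H^2(X_b,\Z)$ lifts $w$ and $\xi^2\ge-k$. The \emph{wall} is the compact set
\[
W=\{(b,\xi)\in\widehat B\mid\xi^+=0\}.
\]
A point of $W$ gives an ASD connection on $\R\oplus L$, where $c_1(L)=\xi$. Hence it gives a copy of $\Sym^lX_b$ in $\overline M$, with $4l=k+\xi^2$. The classes $\pm\xi$ give the same copy. These copies make up the reducible locus $\Red\subset\overline M$. There are no flat connections, since $w\ne0$.

We take the family of metrics to be generic, over $B$ and over $\partial B$, and a product on a collar. By the generic metrics theorem \cite[\S4.3]{DK}, the parametrized moduli spaces of irreducible connections are then cut out transversally, and so is $W$. The stratum of $\overline M\setminus\Red$ with $j$ bubbles has codimension $4j$.

On any closed oriented $4$-manifold, Donaldson orients the determinant line $\lambda(A)$ of $d_A^*+d_A^+$, given a homology orientation and an integral lift $\xi$ of $w_2$ (see \cite{D2} and \cite[\S7.1]{DK}). We use the following properties, which also fix our normalization.
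\begin{itemize}
\item At a reducible connection on $\R\oplus L$ with $c_1(L)=\xi$, the orientation is the product of the homology orientation and the complex orientation of the $L$-part.
\item Adding a concentrated instanton multiplies it by the complex orientation of the framed one-instanton moduli space of $\R^4$.
\item Replacing $\xi$ by $\xi+2c$ changes it by $(-1)^{c^2}$.
\end{itemize}
The two orientations so obtained for each $X_b$ form a double cover of $B$, and we assume given a section $\mathfrak o$. (Like the invariance of $w$, this can be arranged on a finite cover of $B$.) At $(b,\xi)\in\widehat B$ there is one orientation of $H^+$ which, together with the lift $\xi$, gives $\mathfrak o$. We use it to orient $W$ as the zero set of $\xi^+$.

By Lemma~\ref{pontryagin}, the class $-p_1/4$ of the universal bundle has a natural extension $\mathbf p$ to $(\overline M\setminus\Red)\times_B\X$. Put $\mu(\alpha)=\pi_*(\mathbf p\,\alpha)$ for $\alpha\in H^*(\X)$. We take $\alpha=\sum z_i\alpha_i$, where $z_i$ is a formal variable of the same parity as $\alpha_i$. If $B$ is closed and $W$ is empty, then $\overline M$ is a compact pseudomanifold. The \emph{Donaldson invariants of the family} are
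\begin{equation}\label{invariants}
\Phi_k(B;\gamma,\alpha)=\int_{\overline M}\gamma\exp\mu(\alpha),\qquad\gamma\in H^*(B).
\end{equation}
They are unchanged under deformations of the metrics which keep $W$ empty. So they are also defined, by a small perturbation, for nongeneric metrics with empty wall.

When $B$ is a point these are the usual invariants. Indeed, the class of a cycle $\Sigma$ is the standard one on the set where no bubble is near $\Sigma$. Hence \eqref{invariants} is computed by the geometric representatives of \cite[\S9.2]{DK}.

\subsection{Nekrasov partition function}
Let $M_0(l)$ be the Uhlenbeck space of framed $SU(2)$-instantons of charge $l$ on $\R^4=\C^2$. It is an affine variety of complex dimension $4l$, resolved by the moduli space of framed sheaves \cite{D1,NY}. The torus $T^2$ acts on $\C^2$ with weights $\ve_1,\ve_2$, and $S^1\subset SO(3)$ rotates the framing. Our $t$ is $2a$ in the notation of \cite{GNY}. The $S^1$-fixed set is $\Sym^l\C^2$, and the only fixed point of $T^2\times S^1$ is $l\cdot0$. Defining the integrals by localization, put
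\begin{gather*}
Z^{\rm inst}=\sum_{l\ge0}Z_l\Lambda^{4l},\qquad Z_l=\int_{M_0(l)}1,\\
\F^{\rm inst}(t;\Lambda)=\ve_1\ve_2\log Z^{\rm inst}=\sum_{n\ge1}\F_n(t)\frac{\Lambda^{4n}}{n!}.
\end{gather*}
Each $\F_n$ is a homogeneous rational function of degree $2-4n$, even in $t$ and symmetric in $\ve_1,\ve_2$. By \cite{NY,NO} it is regular at $\ve_1=\ve_2=0$. We may therefore regard it as an element of $\Q[p_1,\eu][[t^{-1}]]$, where $p_1=\ve_1^2+\ve_2^2$ and $\eu=\ve_1\ve_2$. For example $\F_1=2/(p_1+2\eu-t^2)$.

Define polynomials $m_n$ of degree $n$ by
\begin{equation}\label{todd}
\frac{\ve_1\ve_2(1+e^{\ve_1+\ve_2})}{(e^{\ve_1}-1)(e^{\ve_2}-1)}=\sum_{n\ \rm even}m_n.
\end{equation}
Thus $m_0=2$ and $m_2=(p_1+3\eu)/6$. We put
\[
\F^{\rm pert}(t;\Lambda)=t^2\log\frac t\Lambda-\frac32t^2+m_2\log t-\sum_{n\ge4,\ n\ \rm even}(n-3)!\,m_nt^{2-n}
\]
and $\F=\F^{\rm pert}+\F^{\rm inst}$. This differs from $\ve_1\ve_2F$ of \cite{GNY} only by $m_2\log\Lambda$ and by the terms which come from the branch of $\log(-t)$.

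\section{Instantons near a reducible ideal connection}\label{local}

A \emph{background} over a compact manifold $S$, possibly with corners, consists of
\begin{itemize}
\item a submersion $Y\to S$ with oriented Riemannian $4$-dimensional fibres,
\item sections $x_1,\dots,x_l$, whose images have union $|\bx|$,
\item a Hermitian line bundle $L$ on $Y$ with a fibrewise connection $A_0$ which is ASD near $|\bx|$.
\end{itemize}
The fibres need not be compact or connected, and their topology may vary. We write $\bx=x_1+\dots+x_l$ for the section of $\Sym^l_SY$. In this section we attach to a background a class $c(\bx)\in H^*(S)[t,t^{-1}]$.

\subsection{The equations}
Let $\g=\R\oplus L$, and let $\HL=\R\oplus\g$ be the associated bundle of quaternion algebras. A \emph{configuration} on $Y_s$ is a triple $(V,A,\phi)$, taken up to isomorphism. Here $V$ is a Euclidean right $\HL$-module of rank one, $A$ is a connection compatible with the metric and the module structure, and $\phi$ is a section with compact zero set.

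The skew $\HL$-linear endomorphisms form an $SO(3)$-bundle $\ad V$, whose curvature we denote by $F_A$. The curvature of $V$ is $F_A$ acting on the left minus $F_{A_0}$ acting on the right. The \emph{charge} is the number of zeros of $\phi$, with the sign such that $p_1(\ad V)=p_1(\g)-4\cdot\text{charge}$ on a closed fibre. The \emph{trivial} configuration is $(\HL,A_0,1)$. The circle acts on $\HL$ by rotating $L$, and hence on configurations by twisting the module structure. A configuration on which $\phi$ does not vanish identically on any component has no automorphisms.

Where $\phi\ne0$, write $\phi=e^fu$ with $|u|=1$ and $\nabla u=ua$. Put $\psi=(a,f)\in\Omega^1(\g)\oplus\Omega^0$. Then $\nabla\phi=\phi(df+a)$, and
\begin{equation}\label{linear}
\begin{gathered}
\bigl(u^{-1}F_A^+u-F_{A_0}^+,\ \phi^{-1}\nabla^*\nabla\phi\bigr)=D\psi+q(\psi),\\
D\psi=\bigl(d_{A_0}^+a,\ d_{A_0}^*a+\Delta f\bigr),
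\end{gathered}
\end{equation}
where $q$ is a pointwise quadratic expression in $(a,df)$. The operator $D$ is the direct sum of a Dirac type operator and the positive scalar Laplacian. It is elliptic, and unique continuation holds for $D$ and $D^*$.

Choose a neighbourhood $O$ of $|\bx|$ with $A_0$ ASD near $\overline O$. Choose functions $\beta,\chi$ with $\beta=0$ near $\overline O$ and $\chi=1$ near the support of $1-\beta$. We consider only configurations with $\phi\ne0$ outside $O$, and we put
\[
\tau(\psi)=[D,\beta]\psi-\beta\chi q(\psi).
\]

Assume first that $Y\to S$ is a bundle with closed fibres. Suppose given $S^1$-vector bundles $C,K$ over $S$ and the following equivariant linear maps, smooth in $s$:
\begin{itemize}
\item a map $\iota\colon C_s\to\Omega^+(\g)\oplus\Omega^0(\HL)$ and a smoothing operator $R$ on the latter space, whose images vanish near $\overline O$;
\item a map $\kappa(\psi,v)\in K_s$, for $v\in C_s$, which depends on $\psi$ by integration against smooth sections vanishing near $\overline O$.
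\end{itemize}
The equations for a configuration and a vector $v\in C_s$ are
\begin{equation}\label{closed}
\begin{aligned}
&F_A^+=0,\quad\nabla^*\nabla\phi=0&&\text{on }O,\\
&D\psi+\chi q(\psi)=\iota v+R\tau(\psi)&&\text{outside }O,\\
&\kappa(\psi,v)=0.
\end{aligned}
\end{equation}
By \eqref{linear} the first two lines agree near $\partial O$. We call \eqref{closed} a \emph{closed problem} if its linearization at the trivial solution $\psi=0$, $v=0$ is invertible.

After gauge fixing, and up to compact terms and finite dimensional summands, the linearization at any configuration is triangular. Its diagonal entries are $d_A^*+d_A^+$ and $\nabla^*\nabla$. So it is Fredholm, with index $8$ times the charge. As $\nabla^*\nabla+1$ is invertible, the determinant line is $\lambda(A)\otimes\lambda(A_0)^{-1}$. We orient both factors using the lift $c_1(L)$ and the same homology orientation. The result does not depend on the latter.

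\subsection{The moduli space}
An \emph{ideal solution} is a point $s\in S$ and a solution of charge $l-j$ on $Y_s$, together with $j$ unordered points of $O\cap Y_s$, called the bubbles. We give the set $M$ of ideal solutions the Uhlenbeck topology. Thus $s$ and $v$ converge, the configurations converge in $C^\infty$ on compact sets away from the bubbles of the limit, and the energy measures converge on $O$. The trivial solution with bubbles $\bx(s)$ defines a section $\bx\colon S\to M$.

\begin{Proposition}\label{structure}
After replacing $M$ by an invariant open neighbourhood of $\bx(S)$, the following hold.
\begin{enumerate}
\item $M$ is locally compact.
\item At the solution underlying any point of $M$, the linearization of \eqref{closed} for fixed $s$ is surjective.
\item Every fixed point is the trivial solution with $l$ bubbles. Thus $M^{S^1}$ is open in $\Sym^l_SY$.
\end{enumerate}
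\end{Proposition}

\begin{proof}
It suffices to work near one point $\bx(s)$. Choose disjoint small balls $B_i\Subset O$ centred at the distinct points of $\bx(s)$.

(1) Consider the ideal solutions over a compact neighbourhood of $s$ which have no bubble and no zero of $\phi$ outside the balls $\frac12B_i$, and which satisfy $\|\psi\|_{C^2}+|v|\le1$ there. They form a neighbourhood of $\bx(s)$. Given a sequence of them, elliptic estimates give a subsequence on which $\psi$ converges in $C^\infty_{\rm loc}$ outside the closures of these balls. By the Chern--Weil formula the energy on $B_i$ is bounded. So Uhlenbeck's compactness and removable singularity theorems apply on $B_i$.

As $|\phi|^2$ is subharmonic on $B_i$, the sections $\phi$ are uniformly bounded. They converge, along a subsequence, away from the bubbles. The limit is bounded and harmonic, so it extends over the bubbles. Thus the neighbourhood is relatively compact.

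(2) Otherwise there are ideal solutions converging to $\bx(s)$ with nonzero elements $(\eta_n,k_n)$ annihilating the image of the linearization. Here $k_n\in K^*$ and
\[
\eta_n=(\omega_n,\zeta_n)\in\Omega^+(\ad V_n)\oplus\Omega^0(V_n).
\]
Normalize them by $\|\eta_n\|_{L^1}+|k_n|=1$.

On a compact set disjoint from $|\bx|$, trivialize by $\phi_n$. The adjoint equation takes the form
\[
D^*\eta_n+(\chi\,dq_{\psi_n})^*\eta_n=(d\tau_{\psi_n})^*R^*\eta_n-\kappa^*k_n.
\]
The right side is bounded in $C^\infty$. The second term on the left is of lower order, with coefficients tending to $0$. So a subsequence converges in $C^\infty_{\rm loc}$ away from $|\bx|$, to a pair $(\eta,k_\infty)$.

On $B_i$ the adjoint equations are
\[
\nabla^*\nabla\zeta_n=0,\qquad(d^+_{A_n})^*\omega_n=-P(\nabla\zeta_n\otimes\phi_n+\nabla\phi_n\otimes\zeta_n),
\]
where $P\colon V_n\otimes V_n\to\ad V_n$ is the parallel projection. The first equation bounds $\sup|\zeta_n|$ and $\|\nabla\zeta_n\|_{L^2}$ on $B_i$ in terms of data on $\partial B_i$. In the same way
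\[
\int_{B_i}|\nabla\phi_n|^2=\int_{\partial B_i}\langle\phi_n,\nabla_{\rm normal}\phi_n\rangle\longrightarrow0.
\]
Apply $d^+_{A_n}$ to the second equation. The second derivatives on the right drop out, because the curvature of $V_n$ is ASD on $B_i$. The Weitzenb\"ock formula on $\Omega^+(\ad V_n)$ involves only $F_{A_n}^+=0$ and the Riemann curvature. So Kato's inequality gives, weakly,
\[
\Delta|\omega_n|\le c_0|\omega_n|+c_0|\nabla\zeta_n||\nabla\phi_n|,
\]
with $c_0$ depending only on the metric. The last term tends to $0$ in $L^1$. As $B_i$ is small, the Dirichlet Green's operator of $\Delta-c_0$ is positive and bounded on $L^1$. Hence
\[
|\eta_n|\le\mathrm{const}+r_n\quad\text{on }B_i,\qquad\|r_n\|_{L^1}\to0.
\]

It follows that $\eta$ is bounded and that $\|\eta\|_{L^1}+|k_\infty|=1$. On the punctured balls $D^*\eta=0$, and isolated singularities of bounded solutions are removable. So $(\eta,k_\infty)$ is a nonzero element of the cokernel at the trivial solution. This is a contradiction.

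(3) Consider fixed points converging to $\bx(s)$. For each of them and each unit $g\in\C\subset\HL$, there is a parallel $\HL$-linear automorphism of $V_n$ taking $\phi_n$ to $\phi_ng$. So $\ad V_n$ has a parallel unit section, and $F_{A_n}$ is its product with a closed real $2$-form. On $B_i$ this form is ASD and bounded in $L^2$, hence bounded in $C^\infty_{\rm loc}$. Thus no curvature concentrates, and the underlying solutions converge to the trivial one in $C^\infty$ on the whole fibre. They eventually have charge $0$, and by the inverse function theorem they are eventually trivial.
\end{proof}

\begin{Remark}\label{omit}
The proofs of (1) and (2) do not use the equation $\kappa=0$. Suppose that $K=K_0\oplus K_1$, where $K_1$ has weight one, and impose only $\kappa_0=0$. The resulting space is again locally compact near $\bx(S)$, and it has the same fixed set as $M$. On each manifold of underlying solutions, $\kappa_1$ is a fibrewise submersion.
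\end{Remark}

By (2), the solutions without bubbles form a manifold which submerges onto its image in $S$, with oriented fibres of dimension $8l$. The part with $j$ bubbles has fibre dimension $8l-4j$. So \S\ref{integration}(b) applies to $p\colon M\to S$.

The fibres of $\Sym^l_SY$ are oriented orbifolds. Hence the section $\bx$ has a Thom class $\theta\in H_c^{4l}(M^{S^1})$, supported on $\bx(S)$ and with fibre integral $1$. Its pullback to the fibre power $Y^l_S$ is the sum of the Thom classes of the $l!$ permutations of $(x_1,\dots,x_l)$. We define the \emph{class of the problem} to be
\begin{equation}\label{class}
p_*\tilde\theta\in H^*(S)[t,t^{-1}].
\end{equation}
It does not depend on the neighbourhood $M$, and it commutes with base change. Taking the base $S\times[0,1]$, we see that it is invariant under homotopies of all the data.

\subsection{Open manifolds}
A \emph{propagator} on $Y\to S$ is a smooth family of $S^1$-equivariant pseudodifferential operators $G_s\colon C_c^\infty\to C^\infty$ with $DG=1$ and $GD=1$ on compactly supported sections. Propagators restrict to open subsets. They can be averaged by a partition of unity on $S$.

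If the fibres are closed and $(\psi,v)\mapsto(D\psi-\iota v,\kappa(\psi,v))$ is invertible, define $\widehat Gr=\psi$ by
\begin{equation}\label{green}
D\psi-\iota v=r,\qquad\kappa(\psi,v)=0.
\end{equation}
This is a propagator on the complement of the supports of $\iota$ and $\kappa$.

Now let $U$ be a relatively compact open subset of a fibre $Y_{s_0}$ which has no compact component. For $s$ near $s_0$ we may regard $U$ as a subset of $Y_s$. Let $\widehat Y$ be the double of a compact domain containing $\overline U$ in its interior. Extend the metrics, the line bundle and the connections from $U$ to $\widehat Y$. Take $\rho\ge0$ supported outside $\overline U$ and nonzero on each component. Let $\iota$ be multiplication by $\rho$ on $\ker D_{s_0}^*$, and let $\kappa$ be the pairing with $\rho\ker D_{s_0}$. By unique continuation, \eqref{green} is uniquely solvable at $s_0$, and hence near $s_0$. We call this a \emph{closing} of $U$.

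In particular, every background has a propagator on a neighbourhood of $|\bx|$. The same construction solves $d^+a=-F^+$ near $|\bx|$. So any line bundle has a connection which is ASD near $|\bx|$, and any two choices of metric and connection are joined by a path of backgrounds.

Given a propagator $G$, and $O,\beta,\chi$ as before with $\chi$ compactly supported, the \emph{open problem} is
\begin{equation}\label{open}
\begin{aligned}
&F_A^+=0,\quad\nabla^*\nabla\phi=0&&\text{on }O,\\
&D\psi+\chi q(\psi)=0&&\text{outside }O,\\
&\beta\psi=G\tau(\psi).
\end{aligned}
\end{equation}
The second line gives $\tau(\psi)=D(\beta\psi)$. Since $GD=1$, the last condition does not depend on $\beta$. The solutions are unchanged if $Y$ is replaced by a neighbourhood of the support of $\chi$.

\begin{Lemma}\label{closing}
Locally over $S$, an open problem has the same space of ideal solutions as a closed problem. The orientations obtained in this way agree near $\bx(S)$.
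\end{Lemma}

\begin{proof}
Take a closing of a set $U$ containing the support of $\chi$. Take $\chi'\in C_c^\infty(U)$ equal to $1$ near that support. As $D(G-\widehat G)=0$ on $U$, the operator $G-\widehat G$ is smoothing there. Consider \eqref{closed} on $\widehat Y$ with
\[
R=[D,\chi'](G-\widehat G)\chi'.
\]
For a solution put $\tau=\tau(\psi)$ and $\psi'=\chi'(G-\widehat G)\tau$. Then $D\psi'=R\tau$, so
\[
D(\beta\psi-\psi')-\iota v=\tau,\qquad\kappa(\beta\psi-\psi',v)=0.
\]
Hence $\beta\psi=\widehat G\tau+\psi'$, which equals $G\tau$ where $\chi'=1$. Extending by $G\tau$ we get a solution of \eqref{open}. Conversely, given a solution of \eqref{open}, the formula $\beta\psi=\widehat G\tau+\psi'$ and \eqref{green} define a solution on $\widehat Y$. These constructions are continuous and mutually inverse.

The linearized computation identifies the kernel at the trivial solution with the space of $\psi$ satisfying $D\psi=0$ and $\psi=GD\psi$. This space is zero. The index is zero, so we have a closed problem.

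For the orientations, shrink $O$ to a union of small balls. Consider all configurations, solutions or not, for which $\psi$ is small outside $O$. Their linearized operators are surjective modulo sections supported in $\overline O$, because this holds when $\psi=0$ outside $O$. The computation above applies to the linearized equations with a right side supported in $\overline O$. It therefore identifies the determinant lines of any two closings over this space of configurations.

This space is connected once the charge in each ball is fixed. So we may compare the orientations at a configuration made of $l$ concentrated instantons. There both are, by \S\ref{donaldson}, the product of the complex orientations of $l$ copies of the framed one-instanton moduli space.
\end{proof}

Thus Proposition~\ref{structure} holds for open problems, and their class is defined by \eqref{class}.

\begin{Proposition}\label{properties}
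All open problems on neighbourhoods of $|\bx|$ have the same class $c(\bx)$, and it has the following properties.
\begin{enumerate}
\item It depends only on the germ of $(Y,L,x_1,\dots,x_l)$ along $|\bx|$, and it commutes with base change.
\item If $Y=Y'\sqcup Y''$ and $\bx=\bx'+\bx''$, then $c(\bx)=c(\bx')c(\bx'')$.
\item It is the class of any closed problem with $R=0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Given two open problems, shrink $O$ and deform both functions $\chi$ linearly to one with small support. Then restrict to a common neighbourhood and interpolate linearly between the propagators. So the classes agree. Metrics and connections are compared over $S\times[0,1]$, which proves (1).

For (2) take a block diagonal propagator. Then $M=M'\times_SM''$ near $\bx(S)$, and $\theta=\theta'\theta''$. The orientations agree, by the comparison at concentrated instantons.

For (3), deform $\chi$ to a function supported away from $\iota$ and $\kappa$. This does not change the linearization at the trivial solution. The proof of Lemma~\ref{closing}, with $G=\widehat G$, identifies the result with an open problem.
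\end{proof}

If $S$ is not compact, we define $c(\bx)$ degree by degree using a compact exhaustion. This is possible since we have rational coefficients.

\section{Comparison with the partition function}\label{comparison}

For $I\subset\{1,\dots,l\}$, let $\Delta_I\in H^{4|I|-4}(S)$ be the pullback by $(x_i)_{i\in I}$ of the Thom class of the small diagonal in $Y^I_S$. Put $\xi=c_1(L)$, and evaluate $p_1$ and $\eu$ on the vertical tangent bundle. The product $\Delta_I\,x_i^*\F_{|I|}(t+\xi)$ is the same for all $i\in I$, so we omit $x_i^*$.

\begin{Theorem}\label{localformula}
For every background,
\[
c(\bx)=\sum_P\prod_{I\in P}\Delta_I\,\F_{|I|}(t+\xi),
\]
where $P$ runs over the partitions of the set $\{1,\dots,l\}$.
\end{Theorem}

We first show that the section $\phi$ amounts to a framing. Then we prove the theorem when all the points coincide, and finally we reduce the general case to this one.

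\subsection{Framings}
Assume that the fibres are closed, connected and simply connected. Let $\mathbb A$ be the algebra of parallel sections of $\HL$ on a fibre. We assume either that $A_0$ is flat on all fibres, so that $\mathbb A\cong\mathbb H$, or that it is flat on none, so that $\mathbb A=\C$. Let $\rho\ge0$ be a function which vanishes near $|\bx|$ and is not identically zero on any fibre.

\begin{Lemma}\label{eigen}
Suppose that $(V,A)$ is sufficiently close to $(\HL,A_0)$ in $C^\infty_{\rm loc}$ away from $|\bx|$. Then the solutions $(\phi,\lambda)\in\Omega^0(V)\times\mathbb A$ of
\begin{equation}\label{eigeneq}
\nabla^*\nabla\phi=\rho\,\phi\lambda,\qquad\int\rho\log|\phi|=0
\end{equation}
with $\lambda$ small form one orbit under right multiplication of $\phi$ by the unit sphere of $\mathbb A$. They are cut out transversally. As $A$ tends to $A_0$, they tend to the orbit of $(1,0)$ away from $|\bx|$.
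\end{Lemma}

\begin{proof}
Pairing the equation with $\phi\lambda'$, for imaginary $\lambda'\in\mathbb A$, shows that $\lambda$ is real. The inequalities of Kato and Poincar\'e give
\[
\|\phi\|_{L^2}^2\le\mathrm{const}\Bigl(\|\nabla\phi\|_{L^2}^2+\int\rho|\phi|^2\Bigr)
\]
uniformly in $A$. So the lowest eigenvalue $\min\|\nabla\phi\|^2/\int\rho|\phi|^2$ is attained. It tends to $0$ as $A$ tends to $A_0$, since the section $1$ can be cut off near $|\bx|$ with arbitrarily small Dirichlet integral.

Consider eigensections with $\int\rho|\phi_n|^2=1$ and $\lambda_n\to0$, for connections tending to $A_0$. A subsequence converges away from $|\bx|$ to a parallel section. The limit is nonzero, because $\rho$ is supported away from $|\bx|$. Two such sequences therefore cannot span $\rho$-orthogonal $\mathbb A$-lines. Hence the eigensections with small eigenvalue form a single line $\phi\mathbb A$. The second equation fixes the scale.

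Finally, $\nabla^*\nabla-\lambda\rho$ has kernel and cokernel $\phi\mathbb A$. The variations of $\lambda$ span the cokernel, and rescaling $\phi$ varies the second equation.
\end{proof}

\subsection{A single point}

\begin{Lemma}\label{point}
Theorem~\ref{localformula} holds if $Y$ is an oriented vector bundle and all $x_i$ are the zero section.
\end{Lemma}

\begin{proof}
Here $\Delta_I=\eu^{|I|-1}$. By the exponential formula, the assertion is
\[
c(\bx)=(l!\,\eu^lZ_l)(t+\xi).
\]
By Proposition~\ref{properties}(1), $c(\bx)$ is a characteristic class of $Y$ and $L|_S$. By the splitting principle we may assume that $Y$ is a sum of two complex line bundles.

Compactify the fibres to round spheres, and let $L$ be pulled back from $S$ and flat on the fibres. Take a rotation invariant $\rho$ supported near $\infty$. Consider \eqref{closed} with
\[
\chi=1,\qquad R=0,\qquad C=\mathbb A,\qquad\iota\lambda=\rho\lambda,\qquad\kappa=\int\rho f.
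\]
It is a closed problem, because $H^1(S^4)=H^+(S^4)=0$. Its equations are $F_A^+=0$ and \eqref{eigeneq}. Use $\phi(\infty)/|\phi(\infty)|$ as a framing. By Lemma~\ref{eigen}, $M$ is then the bundle associated with a neighbourhood of $l\cdot0$ in $M_0(l)$, with its complex orientation. The parameter of the framing circle becomes $t+\xi$.

By the localization theorem, $[M_0(l)]=y\,[\Sym^l\C^2]$ in $(T^2\times S^1)$-equivariant homology. Here $y$ is a rational function whose denominator is a product of linear forms involving $t$. As $\theta$ has fibre integral $1$, we get $c(\bx)=y(t+\xi)$. Localizing further to $l\cdot0$ gives $Z_l=y/(l!\,\eu^l)$.
\end{proof}

\subsection{The general case}\label{universal}

\begin{proof}[Proof of Theorem~\ref{localformula}]
Both sides commute with base change and are multiplicative for disjoint unions. Suppose that any two of the $x_i$ are either equal everywhere or distinct everywhere. Then the germ of $Y$ is a disjoint union of vector bundles, and the theorem follows from Lemma~\ref{point}. We will induce an arbitrary germ from a family whose cohomology is detected on strata of this kind.

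Take $n'\gg n\gg\dim S$. Let $\Gamma$ be the product of $\C P^{n'}$ and the Grassmannian of oriented $(n-4)$-planes in $\R^{n'}$. Let $E\to\Gamma$ be the tautological bundle of rank $n-4$. Embed the total space of $E$ in some $\R^r$, with tubular neighbourhood $\Omega\to E$. Let $\Omega_0\subset\Omega$ be the preimage of the zero section. It is a cooriented submanifold of codimension $n-4$, homotopy equivalent to $\Gamma$, and it carries the line bundle pulled back from $\C P^{n'}$.

Shrink $Y$, embed it fibrewise in $S\times\R^n$, and embed $S$ in some $\R^m$. Classify $L$ and the fibrewise normal bundle by a map to $\Gamma$, and extend this map to a tubular neighbourhood. We obtain a smooth map $g\colon\R^m\times\R^n\to\R^r$ such that, near $|\bx|$, each $g_s$ is transverse to $\Omega_0$ with preimage $Y_s$.

Let $\mathcal P$ be the space of polynomial maps $\R^n\to\R^r$ of degree less than $2l$, and put
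\[
Y'=\{(s,h,x)\in\R^m\times\mathcal P\times\R^n\mid g_s+h\text{ meets }\Omega_0\text{ transversally at }x\}.
\]
Then $Y'\to\R^m\times\mathcal P$ is a submersion with oriented $4$-dimensional fibres, and $Y'$ carries a line bundle. Over the $l$-th fibre power $S'$ of $Y'$ this family has $l$ tautological sections. Our germ is induced by a map $S\to S'$. So it suffices to prove the theorem on $S'$ in degrees at most $\dim S$.

Let $S'_P\subset S'$ be the submanifold on which the coincidences among the points are exactly those of the partition $P$. Let $J$ be the space of pairs consisting of a point of $\Omega_0$ and a linear map $\R^n\to\R^r$ transverse to $\Omega_0$ at that point. By Hermite interpolation, taking $1$-jets makes $S'_P$ an affine bundle over
\[
\R^m\times\mathrm{Conf}_{|P|}(\R^n)\times J^{|P|}.
\]
The configuration space is $(n-2)$-connected. Taking the preimage of the tangent space of $\Omega_0$, and the line, gives a map $J\to\mathrm{Gr}_4^+(\R^n)\times\C P^{n'}$. Its homotopy fibre is the Stiefel manifold of $(n-4)$-frames in $\R^{n'}$, which is highly connected. So in our range of degrees
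\[
H^*(S'_P)=\bigotimes_{I\in P}\Q[p_{1,I},\eu_I,\xi_I].
\]
The normal bundle of $S'_P$ has Euler class $\prod_I\eu_I^{|I|-1}$, and multiplication by this class is injective in our range.

Now add the strata one at a time, in order of increasing codimension. A class which vanishes on the union of the earlier strata is the Gysin image of a class on the new stratum. If it also vanishes on the new stratum, then the latter class is killed by the Euler class, and so it is zero. Hence $H^*(S')\to\bigoplus_PH^*(S'_P)$ is injective in our range. On each $S'_P$ the theorem holds by the first paragraph.
\end{proof}

\section{The wallcrossing formula}\label{global}

We return to the situation of \S\ref{donaldson}. On $\X\times_BW$ let $\xi$ be a rational class which restricts to the tautological class on each fibre. It exists because $H^1(X)=0$ and $\pi^*$ is injective, the Euler number of $X$ being nonzero. We evaluate $p_1,\eu$ on the vertical tangent bundle and expand $\F(t+\xi;\Lambda e^{\alpha/4})$ in powers of $\xi$ and $\alpha$.

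The logarithmic terms of $\pi_*\F$ are $(\xi^2+1+b_+)\log t-\xi^2\log\Lambda$. So $\exp\pi_*\F$ is a series in $\Lambda$ and the $z_i$ with coefficients in $H^*(W)[t,t^{-1}]$. Another choice of $\xi$ translates $t$ by a nilpotent class, which does not change residues.

\begin{Theorem}\label{main}
Suppose that the wall $W$ has no point over $\partial B$. Then for all $\gamma\in H^*(B)$,
\[
\Phi_k(\partial B;\gamma,\alpha)=\frac\epsilon2\int_W\gamma\,\Res\Bigl[\exp\pi_*\F\bigl(t+\xi;\Lambda e^{\alpha/4}\bigr)\Bigr]_{\Lambda^k}.
\]
Here $[\ ]_{\Lambda^k}$ denotes the coefficient of $\Lambda^k$. The sign $\epsilon$ depends only on $b_+$, on the parity of $\dim B$, and on the conventions for orienting boundaries, zero sets and quotients.
\end{Theorem}

The rest of this section is the proof. All signs written $\pm$ are of the same nature as $\epsilon$.

We may pull back the family along $\pi$ itself and multiply $\gamma$ by $\eu/\int_X\eu$. This changes neither side, and transversality is preserved. So we assume that $\pi$ has a section. Then there is a line bundle $L$ on $\X\times_B\widehat B$ which restricts to the tautological class on each fibre, and we take $\xi=c_1(L)$. Write $\mu=\gamma\exp\mu(\alpha)$.

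\subsection{Marking the bubbles}
The class $1\in H^0(\overline M)$ restricts to $1$ on both $\Red$ and $\overline M|_{\partial B}$. So the coboundaries of these two restrictions add up to zero, and
\begin{equation}\label{stokes}
\Phi_k(\partial B;\gamma,\alpha)=\pm\int_{\overline M\setminus\Red}\delta(1_{\Red})\,\mu.
\end{equation}
The integral can be computed in any neighbourhood of $\Red$.

Fix a component $W_0$ of $W$ and put $4l=k+\xi^2$. Let $\widetilde W$ be a small closed tubular neighbourhood of $W_0$ in $\widehat B$. Let $S\subset\widetilde S$ be the $l$-th fibre powers of $\X$ over $W_0\subset\widetilde W$. The family $Y=\X\times_B\widetilde S$ has tautological sections $x_1,\dots,x_l$.

The Thom class $\theta$ of $\bx(S)$ in $\Sym^l_{W_0}\X\times_{W_0}S$ has integral $l!$ along the fibres of $S\to W_0$. This integration commutes with $\delta$. Moreover, as $W_0$ varies, the spaces $\Sym^l_{W_0}\X$ form a double cover of $\Red$. So \eqref{stokes} becomes
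\begin{equation}\label{marked}
\Phi_k(\partial B;\gamma,\alpha)=\pm\frac12\sum_{W_0}\frac1{l!}\int_Q\delta(\theta)\,\mu,
\end{equation}
where $Q$ is the irreducible part of an arbitrarily small neighbourhood of $\bx(S)$ in $\overline M\times_B\widetilde S$.

\subsection{Thickening the moduli space}
Choose $\rho$ on $Y$ as in Lemma~\ref{eigen}. By unique continuation, $\rho H^+$ is a complement to the image of $d^+$ on real $1$-forms. So $L$ has a fibrewise connection $A_0$ with $F_{A_0}^+=\rho h$, where $h$ is a section of $H^+$ over $\widetilde S$. This makes $Y$ a background. Up to a constant factor, $h$ is the image of $\xi^+$ under a positive definite automorphism of $H^+$. Thus $h$ vanishes transversally along $S$, and over $S$ the connection $A_0$ is the reducible ASD connection.

The operator $D$ has a part of weight zero and a part
\[
D_L=d_{A_0}^*+d_{A_0}^+\colon\Omega^1(L)\to\Omega^0(L)\oplus\Omega^+(L)
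\]
of weight one. The first has kernel $\R$ and cokernel $\C\oplus H^+$. Over $S$ the cokernel of $D_L$ lies in $\Omega^+(L)$, since $A_0$ is ASD and $L$ has no parallel section.

By unique continuation and compactness, there are a complex vector bundle $C_1$ and a map $\iota_1\colon C_1\to\Omega^+(L)$, supported where $\rho>0$, such that $D_L-\iota_1$ is surjective over $S$. After shrinking $\widetilde W$ it is surjective over $\widetilde S$. Let $K_1$ be its kernel. The form $\int\rho|a|^2+|v_1|^2$ is definite on $K_1$, and we let $\kappa_1$ be the projection to $K_1$ which it defines. Put
\begin{gather*}
C=\C\oplus H^+\oplus C_1,\qquad\iota(\lambda,v_+,v_1)=(\rho v_++\iota_1v_1,\ \rho\lambda),\\
K=\R\oplus K_1,\qquad\kappa=(\kappa_0,\kappa_1),\qquad\kappa_0=\textstyle\int\rho f.
\end{gather*}
With $\chi=1$ and $R=0$ this is a closed problem. Let $M$ be its moduli space.

Let $T\supset M$ be the space obtained by omitting the equation $\kappa_1=0$, as in Remark~\ref{omit}. Over the interior of $\widetilde S$ it is a pseudomanifold, oriented using the complex structure of $K_1$. Its equations are \eqref{eigeneq} and
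\[
u^{-1}F_A^+u=\rho(h+v_+)+\iota_1v_1.
\]
Let $N\subset T$ be the zero set, over the interior of $\widetilde S$, of the equivariant section $\sigma=(h+v_+,v_1)$ of $H^+\oplus C_1$.

\begin{Lemma}\label{framed}
For suitable neighbourhoods, $S^1$ acts freely on $N\setminus N^{S^1}$ with quotient $Q$. The class $\nu=\sigma^*\Th\cap[T]$ restricts on the free part to the pullback of $\pm[Q]$.
\end{Lemma}

\begin{proof}
A point of $N$ is an ideal ASD connection together with a solution of \eqref{eigeneq}. As $X$ is simply connected, an $SO(3)$-bundle with $w_2=w$ is $\ad V$ for a unique $V$, and isomorphisms lift to $V$ uniquely up to sign. Right multiplication of $\phi$ by $U(1)/\pm1$ is our circle action. So by Lemma~\ref{eigen}, $N/S^1$ is a neighbourhood of $\bx(S)$ in $\overline M\times_B\widetilde S$. The orbits over irreducible connections are free. The only reducible connection nearby is $A_0$ over $S$, which gives the fixed points.

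At an irreducible point the parametrized ASD equation is transverse by genericity, and \eqref{eigeneq} is transverse by Lemma~\ref{eigen}. So $\sigma$ is transverse there. The strata of $N\setminus N^{S^1}$ with bubbles have codimension at least $4$, and \S\ref{integration}(a) applies.

Relative to $\widetilde S$, the zero set $N$ is oriented by
\[
\lambda(A)\otimes\lambda(A_0)^{-1}\otimes\det K_1\otimes(\det C_1)^{-1}\otimes(\det H^+)^{-1}.
\]
By the first property in \S\ref{donaldson}, the last four factors cancel up to the line $H^0(X,\R)$. This line is the direction of the orbit, that is, the kernel of the linearization of \eqref{eigeneq}. What remains is $\lambda(A)$, oriented by the lift $\xi$ and our orientation of $H^+$. This is $\mathfrak o$.
\end{proof}

\subsection{The instanton part}
The bundles $\ad V$ form an equivariant family of ideal connections over $N$. By Lemma~\ref{pontryagin}, $\mu$ extends to an equivariant class on all of $N$. On the fixed set $\ad V=\R\oplus L$, and $L$ has equivariant Chern class $t+\xi$. So the restriction of $\mu$ to $\bx(S)$ is
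\[
\mu_0=\gamma\exp\Bigl(-\tfrac14\pi_*\bigl((t+\xi)^2\alpha\bigr)+\sum_ix_i^*\alpha\Bigr).
\]
This expression is defined over $\widetilde S$. Put $\eta=\theta\mu_0$ on $N^{S^1}$. Then $\delta\eta=\delta(\theta)\mu$, so by Lemmas~\ref{residue} and~\ref{framed},
\[
\int_Q\delta(\theta)\,\mu=\pm\Res\int_T\sigma^*\Th\cdot\tilde\eta.
\]
The restriction of the integrand to $T^{S^1}$ is $\eu(C_1)\,h^*\Th\cdot\theta\mu_0$, where Euler classes are equivariant. The compactly supported class
\[
\frac{\eu(C_1)}{\eu(K_1)}\ \kappa_1^*\Th\cdot h^*\Th\cdot\tilde\theta\,\mu_0
\]
has the same restriction. By \S\ref{integration}(c) the two classes are equal. By \S\ref{integration}(a), the factor $\kappa_1^*\Th$ cuts $T$ down to $M$. Integrating along the fibres of $M$ and using Proposition~\ref{properties}(3), we obtain
\begin{equation}\label{link}
\int_Q\delta(\theta)\,\mu=\pm\Res\int_S\frac{\eu(C_1)}{\eu(K_1)}\,\mu_0\,c(\bx).
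\end{equation}

Over $S$, the class $K_1-C_1$ is the index of $D_L$ and is pulled back from $W_0$. So the only factors not pulled back from $W_0$ are $c(\bx)$ and $\exp\sum x_i^*\alpha$. By Theorem~\ref{localformula} and the exponential formula,
\begin{equation}\label{instanton}
\begin{split}
\frac1{l!}\int_{S/W_0}c(\bx)\exp\sum_ix_i^*\alpha
&=\frac1{l!}\sum_P\prod_{I\in P}\pi_*\bigl(\F_{|I|}(t+\xi)e^{|I|\alpha}\bigr)\\
&=\Bigl[\exp\pi_*\F^{\rm inst}(t+\xi;\Lambda e^{\alpha/4})\Bigr]_{\Lambda^{4l}}.
\end{split}
\end{equation}

\subsection{The perturbation part}
The index theorem for families gives
\[
\operatorname{ch}(C_1-K_1)=\pi_*\Bigl(e^\xi\sum_nm_n\Bigr),
\]
because \eqref{todd} is the product of the $\widehat A$-class and the character of the positive spinors. Let $\ell_j(t)$ be the $j$-th derivative of $\log t$, and put $\ell_{-1}=t\log t-t$ and $\ell_{-2}=\frac12t^2\log t-\frac34t^2$. A virtual bundle $E$ of weight one satisfies $\log\eu(E)=\sum_{j\ge0}\operatorname{ch}_j(E)\,\ell_j(t)$. Since $\pi_*$ kills classes of degree less than $4$, Taylor's formula gives
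\[
\log\frac{\eu(C_1)}{\eu(K_1)}=\pi_*\sum_nm_n\ell_{n-2}(t+\xi)=\pi_*\F^{\rm pert}(t+\xi;1).
\]
Therefore
\begin{equation}\label{perturbation}
\exp\pi_*\F^{\rm pert}(t+\xi;\Lambda e^{\alpha/4})
=\Lambda^{-\xi^2}\,\frac{\eu(C_1)}{\eu(K_1)}\,\exp\Bigl(-\tfrac14\pi_*\bigl((t+\xi)^2\alpha\bigr)\Bigr).
\end{equation}
Insert \eqref{instanton} and \eqref{perturbation} in \eqref{link}, and the result in \eqref{marked}. As $k=4l-\xi^2$, this proves Theorem~\ref{main}.\qed

\section{Special cases}\label{special}

If $B$ is closed, Theorem~\ref{main} says that the integral over the wall vanishes. When $X$ is negative definite we have $W=\widehat B$, and this is a relation among characteristic classes of the bundle alone. We now turn to $b_+=1$.

\begin{Corollary}\label{bplusone}
Let $b_+=1$, let $B$ be closed and connected, and suppose that the monodromy on $H^2(X,\Z)$ is trivial. Define $\mathfrak o$ by a lift $c_1$ of $w$ and a component of the positive cone. Let $g_0,g_1$ be families of metrics with empty wall, whose period points lie in chambers $\mathcal C_0,\mathcal C_1$ of that component. Then
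\begin{multline*}
\Phi_k^{g_1}(B;\gamma,\alpha)-\Phi_k^{g_0}(B;\gamma,\alpha)\\
=\pm\sum_\xi(-1)^{(\xi-c_1)^2/4}\int_B\gamma\,\Res\Bigl[\exp\pi_*\F(t+\xi;\Lambda e^{\alpha/4})\Bigr]_{\Lambda^k}.
\end{multline*}
The sum is over the lifts $\xi$ of $w$ with $\xi^2\ge-k$ and $\xi\cdot\mathcal C_0<0<\xi\cdot\mathcal C_1$. In particular, the invariants of the family depend only on the chamber.
\end{Corollary}

\begin{proof}
Apply Theorem~\ref{main} to $B\times[0,1]$. The part of the wall belonging to $\xi$ is the zero set of the pairing of $\xi$ with the period point. It is homologous to $\pm[B]$ if $\xi$ separates the two chambers, and to zero otherwise. The integrand is pulled back from $B$. The classes $\xi$ and $-\xi$ contribute equally, as they describe the same part of \eqref{stokes}.
\end{proof}

Let a torus act smoothly on $X$, with $b_+=1$. An invariant metric whose period point lies in a chamber defines equivariant Donaldson invariants. They are the invariants of the associated families over products of projective spaces. Corollary~\ref{bplusone} computes their wallcrossing, with $\pi_*$ the equivariant integral over $X$. Localization on $X$ gives the following.

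\begin{Corollary}\label{torus}
Suppose the fixed points $q$ are isolated, with oriented weights $w_1(q),w_2(q)$. Then the equivariant wallcrossing term of $\xi$ is
\[
\pm(-1)^{(\xi-c_1)^2/4}\Res\exp\sum_q\frac{\F\bigl(t+\xi(q);\Lambda e^{\alpha(q)/4}\bigr)\big|_{\ve_i=w_i(q)}}{w_1(q)w_2(q)}.
\]
\end{Corollary}

Up to the normalizations of $\F$, of $\Lambda$ and of the orientation, this is the expression found in \cite{GNY} for moduli of sheaves on toric surfaces. In these families the class coupled to $\F^{(n,g)}$ is $\sum_q(w_1+w_2)^{2n}(w_1w_2)^{g-1}$. For a toric surface and odd $g$ it is a nonzero sum of squares. So terms of arbitrarily high genus are present in the exponent.

\begin{Corollary}[Kotschick--Morgan conjecture]\label{KMconj}
Let $X$ be a closed oriented simply connected $4$-manifold with $b_+=1$. The wallcrossing term of a class $\xi$ is, apart from the sign $(-1)^{(\xi-c_1)^2/4}$, a polynomial in $\xi$ and the intersection form. Its coefficients depend only on $k$, $\xi^2$, the number of point insertions and the signature of $X$.
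\end{Corollary}

\begin{proof}
Take $B$ to be a point in Corollary~\ref{bplusone}, and let $\alpha$ be the sum of a class of degree $2$ and a multiple of the point class. Then $\pi_*\F$ is a universal linear combination of the integrals of $\xi^2$, $\xi\alpha$, $\alpha^2$, $\alpha$, $p_1$ and $\eu$. This proves the claim for $w\ne0$.

For $w=0$ the invariants are obtained in the usual way from $X\#\overline{\C P}{}^2$, with $c_1$ the exceptional class $E$ and one insertion of $\mu(E)$. The class $\xi$ is then replaced by finitely many classes $\xi+(2n+1)E$, and the same conclusion follows.
\end{proof}

In particular, the hypothesis under which the modular formula of \cite{G} was proved is satisfied.

\begin{Remark}
As a check, take a single manifold with $b_+=1$, a wall with $l=1$, and $\alpha$ of degree $2$. Put $d=k-3$, $a=\xi\alpha/2$ and $K^2=\int_X(p_1+2\eu)$. From $\F_1=2/(p_1+2\eu-t^2)$, the term in Corollary~\ref{bplusone} is
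\[
\Res\ t^{3-d}e^{-ta}\Bigl(-\frac{\alpha^2}{t^2}+\frac{8a}{t^3}-\frac{6\xi^2+2K^2}{t^4}\Bigr).
\]
As $\xi^2=1-d$, this equals
\[
-\frac1{d!}\Bigl((2K^2+2d+6)a^d+d(d-1)\alpha^2a^{d-2}\Bigr).
\]
Up to the orientation convention this is the known formula \cite{KM,FQ}.
\end{Remark}

\appendix
\section{The Pontryagin class of a family of ideal connections}

Let $\pi\colon Y\to Q$ be the pullback of $\X$ by a continuous map. A \emph{family of ideal connections} consists of the following data.
\begin{itemize}
\item A closed set $Z\subset Y$ with finite fibres over $Q$, and a positive integer $n_x$ for each $x\in Z$.
\item An $SO(3)$-bundle on $Y\setminus Z$ with a $C^\infty_{\rm loc}$-continuous family of fibrewise connections, each of which extends over its fibre.
\end{itemize}
Let $\omega_q$ be the sum of the Chern--Weil form of $-p_1$ on $Y_q$ and the current $4\sum n_x\delta_x$. We require that $\omega_q$ be weakly continuous in $q$. The universal bundles over $\overline M\setminus\Red$, and over the spaces $N\times_{S^1}S^{2j+1}$ for $N$ as in \S\ref{global}, are such families.

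\begin{Lemma}\label{pontryagin}
A family of ideal connections has a class $\mathbf p\in H^4(Y)$ which commutes with base change and equals $-p_1/4$ outside $Z$. If the family of connections extends over $Y$ and the bubbles are given by sections $x_1,\dots,x_l$, then $\mathbf p=-p_1/4+\sum_i[x_i]$, where $[x_i]$ is the Thom class.
\end{Lemma}

\begin{proof}
Let $\mathcal D^j$ be the sheaf on $Y$ of weakly continuous families of fibrewise currents of degree $j$. Consider the complex
\[
\mathcal K=(\Z\to\mathcal D^0\to\dots\to\mathcal D^4),
\]
with $\Z$ in degree $0$. By the Poincar\'e lemma $\mathcal K\simeq\pi^{-1}\mathcal T[-1]$, where $\mathcal T$ is the sheaf of continuous $\R/\Z$-valued functions on $Q$.

The family $\omega$ is a $5$-cocycle of $\mathcal K$. A trivialization of this cocycle, taken modulo coboundaries, is a family of differential characters with curvature $\omega$. It has an underlying class in $H^4(Y,\Z)$. Over $Y\setminus Z$ the connections give such a trivialization, with class $-p_1$, by the construction of Cheeger and Simons \cite{CS}.

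The obstruction to extending the trivialization over $Y$ lies in $H^5_Z(Y,\mathcal K)$, and $H^4_Z(Y,\mathcal K)$ acts transitively on the extensions. As $\pi^!=\pi^{-1}[4]$ and $Z$ is proper over $Q$ with finite fibres, Verdier duality \cite[Ch.~III]{KS} gives
\[
H_Z^{5+i}(Y,\mathcal K)=\operatorname{Ext}^i(\pi_*\Z_Z,\mathcal T).
\]
So an extension is unique, and the obstruction is a homomorphism $\pi_*\Z_Z\to\mathcal T$. Sections of $\mathcal T$ are determined by their values. Hence the obstruction vanishes if it vanishes on each fibre. On one fibre an extension is given by the character of the extended connection plus $4n_x$ times the character of each point $x\in Z$.

Define $\mathbf p$ as one quarter of the class of the extension. Uniqueness gives compatibility with base change. The same argument extends the zero character across a section $x_i$, with curvature $\delta_{x_i}$. The class of this extension is supported on the section and has fibre integral $1$, so it is $[x_i]$. The last assertion now follows from uniqueness.
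\end{proof}

\begin{thebibliography}{CMRS}
\bibitem[AB]{AB} M.~F. Atiyah and R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A \textbf{308} (1983).
\bibitem[Ba]{Ba} D.~Baraglia, \emph{Tautological classes of definite 4-manifolds}, arXiv:2008.04519.
\bibitem[CS]{CS} J.~Cheeger and J.~Simons, \emph{Differential characters and geometric invariants}, Lecture Notes in Math. \textbf{1167}, Springer, 1985.
\bibitem[Ch]{Ch} B.~Chen, \emph{A smooth compactification of moduli space of instantons and its application}, arXiv:math/0204287.
\bibitem[CMRS]{CMRS} J.~Cushing, G.~W. Moore, M.~Ro\v cek and V.~Saxena, \emph{Superconformal gravity and the topology of diffeomorphism groups}, arXiv:2311.08394.
\bibitem[D1]{D1} S.~K. Donaldson, \emph{Instantons and geometric invariant theory}, Comm. Math. Phys. \textbf{93} (1984).
\bibitem[D2]{D2} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987).
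\bibitem[D3]{D3} S.~K. Donaldson, \emph{Yang--Mills invariants of four-manifolds}, in Geometry of low-dimensional manifolds 1 (Durham, 1989), Cambridge Univ. Press, 1990.
\bibitem[DK]{DK} S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford Univ. Press, 1990.
\bibitem[FL]{FL} P.~M.~N. Feehan and T.~G. Leness, \emph{An $SO(3)$-monopole cobordism formula relating Donaldson and Seiberg--Witten invariants}, Mem. Amer. Math. Soc. \textbf{256} (2018), no.~1226.
\bibitem[FQ]{FQ} R.~Friedman and Z.~Qin, \emph{Flips of moduli spaces and transition formulas for Donaldson polynomial invariants of rational surfaces}, Comm. Anal. Geom. \textbf{3} (1995).
\bibitem[G]{G} L.~G\"ottsche, \emph{Modular forms and Donaldson invariants for 4-manifolds with $b_+=1$}, J. Amer. Math. Soc. \textbf{9} (1996).
\bibitem[GNY]{GNY} L.~G\"ottsche, H.~Nakajima and K.~Yoshioka, \emph{Instanton counting and Donaldson invariants}, J. Differential Geom. \textbf{80} (2008), arXiv:math/0606180.
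\bibitem[Ka]{Ka} J.~Kalkman, \emph{Cohomology rings of symplectic quotients}, J. Reine Angew. Math. \textbf{458} (1995).
\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[Kz]{Kz} M.~Kazarian, \emph{Multisingularities, cobordisms, and enumerative geometry}, Russian Math. Surveys \textbf{58} (2003).
\bibitem[KM]{KM} D.~Kotschick and J.~W. Morgan, \emph{$SO(3)$-invariants for 4-manifolds with $b_2^+=1$, II}, J. Differential Geom. \textbf{39} (1994).
\bibitem[Le]{Le} T.~G. Leness, \emph{Donaldson wall-crossing invariants via topology}, arXiv:dg-ga/9603016.
\bibitem[LL]{LL} T.-J. Li and A.-K. Liu, \emph{Family Seiberg--Witten invariants and wall crossing formulas}, Comm. Anal. Geom. \textbf{9} (2001).
\bibitem[Mo]{Mo} T.~Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. \textbf{1972}, Springer, 2009.
\bibitem[MW]{MW} G.~Moore and E.~Witten, \emph{Integration over the $u$-plane in Donaldson theory}, Adv. Theor. Math. Phys. \textbf{1} (1997).
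\bibitem[NY]{NY} H.~Nakajima and K.~Yoshioka, \emph{Instanton counting on blowup, I}, Invent. Math. \textbf{162} (2005).
\bibitem[Ne]{Ne} N.~Nekrasov, \emph{Seiberg--Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. \textbf{7} (2003).
\bibitem[NO]{NO} N.~Nekrasov and A.~Okounkov, \emph{Seiberg--Witten theory and random partitions}, Progr. Math. \textbf{244}, Birkh\"auser, 2006.
\bibitem[Ru]{Ru} D.~Ruberman, \emph{An obstruction to smooth isotopy in dimension 4}, Math. Res. Lett. \textbf{5} (1998).
\bibitem[Ta]{Ta} C.~H. Taubes, \emph{Self-dual connections on 4-manifolds with indefinite intersection matrix}, J. Differential Geom. \textbf{19} (1984).
\bibitem[VW]{VW} J.~C. Vink and U.-J. Wiese, \emph{Gauge fixing on the lattice without ambiguity}, Phys. Lett. B \textbf{289} (1992).
\end{thebibliography}
\end{document}
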